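\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\I}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A sharp contact camel theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the contact camel problem in $\R^{2n}\times S^1$ for $n=2,3,4$: a ball of capacity $A$ passes through a hole of capacity $a\leq A$ if and only if $[a,A]$ contains no fraction $k/m\geq1$ with $m\leq n-1$. For every $n$, we show that all but finitely many of these fractions are obstructions, and that a ball whose capacity is not such a fraction passes through a smaller hole. The obstruction comes from equivariant $K$-theory, and the passages from a squeezing construction that works at large scale.
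\end{abstract}

\maketitle

\section{Introduction}

Gromov's non-squeezing theorem \cite{Gro} has a one-parameter companion, the camel theorem of Eliashberg and Gromov \cite{EG}: no symplectic isotopy carries a ball through a smaller hole in a wall. Viterbo \cite{Vit} gave a proof by generating functions. In the contact manifold $\R^{2n}\times S^1$, where $S^1=\R/\Z$, such questions depend on the scale. Eliashberg, Kim and Polterovich \cite{EKP} proved that, for $n\geq2$, a prequantized ball of capacity less than $1$ can be squeezed at will, and that a ball cannot be squeezed into a thinner cylinder when an integer lies between the two capacities (see also Sandon \cite{San}). Chiu \cite{Chi} and Fraser \cite{Fra} then showed that a ball of capacity at least $1$ can never be squeezed into a smaller ball (see also \cite{FSZ}). The contact camel theorem is due to Allais \cite{All}: a ball cannot pass through a hole if an integer lies strictly between their capacities. In view of the theorem of Chiu and Fraser, one may expect this arithmetic assumption to be superfluous at large scale. We will see that it can be weakened when $n\geq3$, but that it can never be removed.

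Throughout the paper $n\geq2$. We identify $\R^{2n}$ with $\C^n$ by $z_j=p_j+\I q_j$, and set
\[
u_j=\pi|z_j|^2,\qquad u=u_1+\dots+u_n,\qquad u'=u_1+\dots+u_{n-1}.
\]
We use the contact form $\alpha=\lambda-\ud\theta$ on $\R^{2n}\times S^1$, where $\lambda=\frac12(p\ud q-q\ud p)$. It differs from $p\ud q-\ud\theta$ by a change of the coordinate $\theta$, which preserves all sets of the form $\widehat U:=U\times S^1$. Let $B(A)=\{u\leq A\}$ be the \emph{closed} ball of capacity $A$, let $P_\pm=\{\pm q_n>0\}$, and let $P_a=\{q_n=0,\ u\geq a\}$ be the wall with a hole of capacity $a$. We say that \emph{the ball of capacity $A$ passes through the hole of capacity $a$} if there are a translate $B\subset P_-$ of $B(A)$ and a compactly supported contact isotopy $(\phi_t)_{t\in[0,1]}$ such that
\[
\phi_0=\id,\qquad \phi_1(\widehat B)\subset\widehat P_+,\qquad \phi_t(\widehat B)\cap\widehat P_a=\varnothing\quad\text{for all }t.
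\]
The position of $B$ in $P_-$ is irrelevant, and a translation suffices when $a>A$. Finally, consider the Farey fractions
\[
\F_n:=\{k/m\ :\ k,m\in\Z,\ 1\leq m\leq n-1,\ k\geq m\}.
\]
Our main result is a complete answer in dimensions $5$, $7$ and $9$.

\begin{thm}\label{thm:main}
Let $n\in\{2,3,4\}$ and $0<a\leq A$. The ball of capacity $A$ passes through the hole of capacity $a$ if and only if $[a,A]\cap\F_n=\varnothing$.
\end{thm}

For instance, in dimension $5$ the ball of capacity $1.99$ passes through the hole of capacity $1.01$. In dimension $7$ it does not, although the ball of capacity $1.49$ does. Both halves of Theorem~\ref{thm:main} come from statements that hold in every dimension.

\begin{thm}\label{thm:rigid}
Let $k/m\in\F_n$ be in lowest terms, and assume that $m=1$ or that $k$ does not divide $(m-1)!$. If $a\leq k/m\leq A$, the ball of capacity $A$ does not pass through the hole of capacity $a$.
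\end{thm}

The case $m=1$ is Allais' theorem. The divisibility assumption is automatic for $m\leq4$, and it excludes only finitely many elements of each $\F_n$, the first being $6/5\in\F_6$.

\begin{thm}\label{thm:flex}
Let $k\geq m\geq1$ be integers and $a>0$. Assume either that
\begin{enumerate}
\item[(i)] $\frac km<a\leq A<\frac km+\frac1{(n-1)m}$, or that
\item[(ii)] $\frac km-\frac1{(n-1)m}<a\leq A<\frac km$ and $k\geq2$.
\end{enumerate}
Then a compactly supported contact isotopy takes $\widehat B(A)$ into $\{u'<a\}$, and the ball of capacity $A$ passes through the hole of capacity $a$.
\end{thm}

Let $\kappa_n(A)\leq A$ be the infimum of the capacities of the holes through which the ball of capacity $A$ passes.

\begin{cor}\label{cor:kappa}
If $A\notin\F_n$, then $\kappa_n(A)<A$. If $k/m$ is as in Theorem~\ref{thm:rigid}, then $\kappa_n=k/m$ on the interval $\big[\frac km,\frac km+\frac1{(n-1)m}\big)$. In particular, $\kappa_n(A)=A$ if and only if $A\in\F_n$, with no exception for $n\leq5$ and with at most finitely many exceptions for each $n\geq6$.
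\end{cor}

The construction also shows that the theorem of Chiu and Fraser does not extend to cylinders, for which the result of \cite{EKP} is optimal.

\begin{cor}\label{cor:cyl}
Let $0<a\leq A$. A compactly supported contact isotopy of $\R^{2n}\times S^1$ takes $\widehat B(A)$ into $\{u_1<a\}$ if and only if $[a,A]$ contains no integer.
\end{cor}

We do not know whether Theorem~\ref{thm:main} holds for $n\geq5$. Two cases remain open. The first concerns those gaps of $\F_n$ whose endpoints both have denominator less than $n-1$, where we compute $\kappa_n$ only on an initial segment. The second concerns the fractions excluded from Theorem~\ref{thm:rigid}.

The proof of Theorem~\ref{thm:rigid} uses the $\Z_k$-symmetry of loops winding $k$ times around $S^1$. This idea goes back to Tamarkin, Chiu and Fraser. Zhang \cite{Zha} derived from it contact capacities which, for $k$ prime, give the corresponding obstruction to \emph{squeezing}. We combine it with a linking argument in the style of Ekeland and Hofer \cite{EH}. Our test loops lie in the hyperplane of the wall, and this replaces the reduction inequalities of \cite{Vit,Bus,All}. Composite values of $k$ are handled by the $K$-theoretic degree, as in \cite{AT,tD}. The proof of Theorem~\ref{thm:flex} uses a variant of the twist maps of \cite[Prop.~1.24]{EKP} to reduce to an equivariant symplectic problem. We solve the latter by induction, displacing discs in reduced planes in the spirit of McDuff's probes \cite{McD} and of Guth's embeddings \cite{Gut}.

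\subsection*{Organization of the paper}
Section~\ref{se:pre} sets up the coordinates and the discrete action functional. Section~\ref{se:lem} contains the three lemmas on which the paper rests. The results stated above are proved in Section~\ref{se:thm}.

\section{Preliminaries}\label{se:pre}

We regard $\Z_k$ as the group of $k$-th roots of unity, and denote its standard character by $L$.

\subsection{Symplectization}\label{se:symp}
Let $M=\R\times S^1\times\C^n$, with coordinates $(x,\theta,z)$ and Liouville form $\lambda-x\ud\theta$. Hamilton's equations read
\begin{equation}\label{eq:ham}
\dot q=\partial_pG,\qquad \dot p=-\partial_qG,\qquad \dot\theta=-\partial_xG,\qquad \dot x=\partial_\theta G.
\end{equation}
Put $\varrho=\sqrt{x^2+u^2}$ and $M^*=\{\varrho>0\}$. A function on $M^*$ is \emph{homogeneous} if the dilation $(x,\theta,z)\mapsto(cx,\theta,\sqrt c\,z)$ multiplies it by $c$, for every $c>0$. The function $\varrho$ is smooth and homogeneous on $M^*$, and its level sets are compact.

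The map $(x,\theta,z)\mapsto(z/\sqrt x,\theta)$ exhibits $\{x>0\}$ as the symplectization of $\R^{2n}\times S^1$. A compactly supported contact isotopy $(\phi_s)$ thus lifts to an isotopy $(\Phi_s)$ of $\{x>0\}$ that preserves the Liouville form and commutes with dilations. This lift is supported in a cone $\{u\leq Cx\}$, so it extends by the identity to $M^*$.

\subsection{Discrete loops}\label{se:loops}
Fix $k\geq1$ and a multiple $N$ of $k$. Let $\mathcal L$ be the finite-dimensional space of maps $\gamma=(x,\theta,z):\frac1N\Z\to\R\times\R\times\C^n$ such that $x$ and $z$ are $1$-periodic and $\theta(t+1)=\theta(t)+k$. The group $\Z_k$ acts on $\mathcal L$ through the generator
\[
\gamma(t)\mapsto\gamma(t+1/k)-(0,1,0).
\]
We take the fixed point $(0,kt,0)$ as the origin, so that the action is linear. Write $Dg(t)=N\big(g(t+1/N)-g(t)\big)$, and let $\la\,\cdot\,\ra$ be the mean over one period. The \emph{discrete action} of a smooth function $G$ on $M$ is the invariant function
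\[
f(\gamma)=Q(z)-\la x\,D\theta\ra-\la G(\gamma)\ra,\qquad Q(z):=\la p\cdot Dq\ra.
\]
Its gradient with respect to the mean is given by
\begin{equation}\label{eq:grad}
\begin{aligned}
\nabla_pf&=Dq-\partial_pG,&\nabla_qf&=-Dp(\,\cdot-1/N)-\partial_qG,\\
\nabla_xf&=-D\theta-\partial_xG,\qquad&\nabla_\theta f&=Dx(\,\cdot-1/N)-\partial_\theta G.
\end{aligned}
\end{equation}

The singular values of $D$ on real periodic functions are $2\pi e_l$, where
\[
e_l=\frac N\pi\sin\frac{\pi l}N,\qquad 0\leq l<N.
\]
Hence, in each of the $n$ coordinate planes, the eigenvalues of $Q$ with respect to $\la u\ra$ are the $2N$ numbers $\pm e_l$. Note that $e_l\leq l$, and that $e_l\to l$ as $N\to\infty$. For $0<l<N/2$, the eigenspace $E_l$ of $e_l$ consists of the loops for which $q$ has frequency $l$ and $p=Dq/(2\pi e_l)$. As a real representation it is the sum of $n$ copies of $L^l$. The sum $E_{\leq0}$ of the eigenspaces with non-positive eigenvalue has dimension $n(N+1)$. We denote by $E'_l$ and $E'_{\leq0}$ the analogous spaces for $z'=(z_1,\dots,z_{n-1})$.

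\subsection{Twisted coordinates}\label{se:twist}
Let $\rho\in[0,\infty)^n$ and $\rho\cdot u=\sum\rho_iu_i$. On the part of the cover $\C^n\times\R$ where $\rho\cdot u\neq1$, put
\[
y_i=\frac{e^{-2\pi\I\rho_i\theta}z_i}{\sqrt{|1-\rho\cdot u|}},\qquad v_i=\pi|y_i|^2.
\]
The coordinates $(y,\theta)$ identify $\{\rho\cdot u<1\}$ with $\Omega_+\times\R$ and $\{\rho\cdot u>1\}$ with $\Omega_-\times\R$, where $\Omega_+=\C^n$ and $\Omega_-=\{\rho\cdot v>1\}$. A computation in polar coordinates gives, on $\Omega_\pm\times\R$,
\begin{equation}\label{eq:twist}
u_i=\frac{v_i}{\rho\cdot v\pm1},\qquad \alpha=|1-\rho\cdot u|\,\big(\lambda(y)\mp\ud\theta\big).
\end{equation}
The deck transformation $\theta\mapsto\theta+1$ acts on $y$ by the rotation $\mathrm{diag}(e^{-2\pi\I\rho_i})$.

Let $(\psi_t)$ be generated by a time-dependent Hamiltonian that is compactly supported in $\Omega_\pm$ and invariant under this rotation. Its action function $a_t$, which satisfies $\psi_t^*\lambda-\lambda=\ud a_t$, is then compactly supported and invariant too. The contact isotopy $(y,\theta)\mapsto(\psi_t(y),\theta\pm a_t(y))$ therefore commutes with the deck transformation. It descends to the quotient and extends by the identity to a compactly supported contact isotopy of $\R^{2n}\times S^1$, which we call the \emph{lift} of $(\psi_t)$.

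\section{Some topological and symplectic lemmas}\label{se:lem}

\subsection{A Borsuk--Ulam lemma}
We use the Thom isomorphism in equivariant $K$-theory with compact supports \cite[\S3]{Seg}. For a complex representation $Z$ of a finite group $\Gamma$, it states that $K_\Gamma(Z)$ is a free module over the representation ring $R(\Gamma)$, generated by a class $t_Z$. The restriction of $t_{Z\oplus Z'}$ to $Z$ is $e(Z')\,t_Z$, where $e(Z')=\prod_i(1-L_i)$ if $Z'$ is the sum of the characters $L_i$. We write $S(Z)$ for the unit sphere of $Z$.

\begin{lem}\label{lem:BU}
Let $1\leq m\leq d$, with $m$ prime to $k$, and consider the representations of $\Z_k$
\[
U=L\oplus\dots\oplus L^{m-1},\qquad V=(U\oplus L^m)^{\oplus d},\qquad W=U^{\oplus(d+1)}.
\]
Let $X_0$ be a real representation. Suppose that there is an equivariant map $g:S(X_0\oplus V)\to S(X_0\oplus W)$ whose restriction to $S(X_0)$ is equivariantly homotopic to the inclusion. Then $m\geq2$ and $k$ divides $(m-1)!$.
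\end{lem}

\begin{proof}
After taking the join with the identity of $S(X_0)$, we may assume that $X_0$ is complex. Extend $g$ radially to a proper map. There is $\xi\in R(\Z_k)$ such that
\begin{equation}\label{eq:thom}
g^*t_{X_0\oplus W}=\xi\,t_{X_0\oplus V}.
\end{equation}
Restricting to $X_0$ gives $e(W)=\xi\,e(V)$, that is,
\begin{equation}\label{eq:euler}
e(U)^{d+1}=\xi\,e(U)^d(1-L^m)^d.
\end{equation}
If $m=1$, then $e(U)=1$ and evaluation of characters at the identity gives $1=0$. So $m\geq2$. We claim that
\begin{equation}\label{eq:cancel}
e(U)=\xi\,(1-L^m)^d.
\end{equation}
It suffices to compare characters at each $\zeta\in\Z_k$. Let $r$ be the order of $\zeta$. If $r=1$, both sides vanish. If $r\geq m$, then $e(U)(\zeta)\neq0$ and we can cancel in \eqref{eq:euler}.

If $1<r<m$, then $e(U)(\zeta)=0$ and we must show that $\xi(\zeta)=0$. Let $\Gamma$ be the subgroup generated by $\zeta$. Since $r$ does not divide $m$, and $U^\Gamma\neq0$, we have
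\[
\dim V^\Gamma=d\dim U^\Gamma<(d+1)\dim U^\Gamma=\dim W^\Gamma.
\]
The map induced by $g$ between the one-point compactifications of the $\Gamma$-fixed subspaces is thus null-homotopic. Restricting \eqref{eq:thom} to $(X_0\oplus V)^\Gamma$ yields $\xi\,e(Z)=0$ in $R(\Gamma)$, where $Z$ is the orthogonal complement of this subspace. As $e(Z)(\zeta)\neq0$, the claim follows.

Since $d\geq m$, equation \eqref{eq:cancel} can be written $(1-L)^{m-1}\omega=0$, with
\[
\omega=\prod_{l=1}^{m-1}(1+L+\dots+L^{l-1})-(1-L)\eta
\]
for some $\eta\in R(\Z_k)$. The character of $\omega$ vanishes away from the identity, so $\omega$ is an integer multiple of the regular representation. Its dimension, which is $(m-1)!$, is then divisible by $k$.
\end{proof}

\subsection{Deformation lemma}
Let $(G_s)$, for $s\in[s_0,s_1]$, be a smooth family of homogeneous functions on $M^*$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Let $f_s$ be the discrete action of the smooth function $\widetilde G_s=\chi(\varrho)G_s$ on $M$, and put $r(\gamma)=\max_t\varrho(\gamma(t))$.

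\begin{lem}\label{lem:def}
Assume that no $G_s$ has a $1$-periodic orbit in $M^*$ winding $k$ times around $S^1$. Then, for every sufficiently large multiple $N$ of $k$, there are $r_1>0$ and a continuous equivariant map
\[
\Psi:\{(s,\gamma)\ :\ f_s(\gamma)<0,\ r(\gamma)\geq r_1\}\longrightarrow\{f_{s_0}<0\}
\]
such that $\Psi(s_0,\gamma)=\gamma$.
\end{lem}

\begin{proof}
By homogeneity, there is a constant $C$ such that
\begin{equation}\label{eq:bounds}
|\partial_x\widetilde G_s|\leq C,\qquad|\partial_z\widetilde G_s|\leq C\sqrt\varrho,\qquad|\partial_\theta\widetilde G_s|+|\partial_s\widetilde G_s|\leq C\varrho.
\end{equation}
We claim that, for $N$ large, every $s$ and every $\gamma$ with $r=r(\gamma)\geq N$ satisfy
\begin{equation}\label{eq:PS}
\max_t\big(|\nabla_xf_s|+r^{-1/2}|\nabla_zf_s|+r^{-1}|\nabla_\theta f_s|\big)\geq1/N.
\end{equation}
Otherwise, take counterexamples $(s_j,\gamma_j)$ with $N_j\to\infty$ and $s_j\to s$. Dilate $\gamma_j$ by the factor $1/r(\gamma_j)$, and shift its $\theta$-component by an integer so that $\theta(0)\in[0,1]$. By \eqref{eq:grad} and \eqref{eq:bounds}, the resulting loops have uniformly bounded difference quotients. A subsequence of their piecewise linear interpolations converges uniformly to a loop $\gamma$ in $M$, with winding number $k$ and $\max\varrho(\gamma)=1$. The rescaled Hamiltonians $\chi(r(\gamma_j)\varrho)G_{s_j}$ converge to $G_s$ in $C^1$ on compact subsets of $M^*$. Passing to the limit in \eqref{eq:grad}, we see that $\gamma$ solves \eqref{eq:ham} for $G_s$ on the non-empty open set of times where $\varrho(\gamma)>0$. Homogeneity gives $|\dot\varrho|\leq C'\varrho$ along solutions, so $\varrho(\gamma)$ never vanishes. Thus $\gamma$ is a $1$-periodic orbit in $M^*$, a contradiction.

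Fix $N$ such that \eqref{eq:PS} holds. At a point $(s,\gamma)$ with $r>N$, varying a single coordinate at a single time gives a vector $Y$ with $|Y_x|\leq r$, $|Y_z|\leq\sqrt r$, $|Y_\theta|\leq1$ and $\ud f_s(Y)\geq r/(3N^2)$. Moreover $|\partial_sf_s|\leq Cr$. So there is a constant $C_1$ such that the conditions
\[
\ud f_s(Y)+\partial_sf_s>0,\qquad|Y_x|<C_1r,\qquad|Y_z|<C_1\sqrt r,\qquad|Y_\theta|<C_1
\]
can be met at every such point. They are open, invariant, and convex in $Y$. A partition of unity and averaging over $\Z_k$ provide a smooth invariant vector field $Y_s$ on $\{r>N\}$ that satisfies them. Along a solution of $\ud\gamma/\ud s=Y_s(\gamma)$, the function $f_s(\gamma)$ increases, while $\log r$ and $\theta$ are uniformly Lipschitz. If $r_1$ is large, a solution with $r\geq r_1$ at some time is therefore defined on the whole of $[s_0,s_1]$. We let $\Psi(s,\gamma)$ be the value at time $s_0$ of the solution equal to $\gamma$ at time $s$.
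\end{proof}

\subsection{Pushing lemma}
In this subsection we work in $\C^d\times\C$, with coordinates $(y_1,\dots,y_d,w)$, and we put $v_i=\pi|y_i|^2$ and $b=\pi|w|^2$. Given integers $1\leq j\leq k$, we let $\Z_k$ act by $\zeta\cdot(y,w)=(\zeta y,\zeta^{-j}w)$, and we define
\[
\mu=\max(v_1-jb,\ v_2-kb,\ \dots,\ v_d-kb).
\]

\begin{lem}\label{lem:push}
Let $\delta\geq0$, and let $C\subset\{\mu>\delta\}$ be a set such that $C\cap\{\mu\leq r\}$ is compact for every $r$. For every $\Lambda>0$, there is a $\Z_k$-invariant time-dependent Hamiltonian, compactly supported in $\{\max_i(v_i-jb)>\delta\}$, whose time-one map takes $C$ into $\{\max_iv_i>\Lambda\}$.
\end{lem}

\begin{proof}
We argue by induction on $d$, for all $j$ simultaneously. Write
\[
c=v_1-jb,\qquad\bar y=(y_2,\dots,y_d),\qquad\bar v=\max_{i\geq2}v_i,\qquad\bar\mu=\bar v-kb,
\]
so that $\mu=\max(c,\bar\mu)$. If $d=1$, we set $\bar v=\bar\mu=-\infty$ and only Step~2 below is needed. We may assume that $C$ is not empty. Choose
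\[
\delta<\delta_1<\delta_2<\delta_3<\delta_4<\min_C\mu,\qquad\Lambda'>k(\Lambda+1)+\delta_4.
\]
The compactness assumption on $C$ is preserved by compactly supported isotopies.

On $\{c>0\}$, write $y_1=|y_1|e^{2\pi\I\vartheta}$ and $w'=e^{2\pi\I j\vartheta}w$. The coordinates $(c,\vartheta,\bar y,w')$ identify $\{c>0\}$ symplectically with $(0,\infty)\times S^1\times\C^{d-1}\times\C$. We have $b=\pi|w'|^2$, and $w'$ is $\Z_k$-invariant. The flow of a Hamiltonian $\beta(c)H_t(\bar y,w')$ preserves $c$, and moves $(\bar y,w')$ by the flow of $H_t$ multiplied by the constant $\beta(c)$.

\smallskip
\emph{Step 1: opening a gap.} On $C\cap\{\delta_1\leq c\leq\delta_4\}$ we have $\bar\mu=\mu$. The projection of this set to the $(\bar y,w')$-space thus satisfies the assumptions of the lemma, with $(d,j)$ replaced by $(d-1,k)$. Let $H_t$ be the Hamiltonian provided by induction for the constant $\Lambda'$. It is supported in $\{\bar\mu>\delta\}$, so the flows of its multiples preserve this set. Choose $\beta$ supported in $(\delta_1,\delta_4)$ and equal to $1$ on $[\delta_2,\delta_3]$. The time-one map of $\beta(c)H_t(\bar y,w')$ takes $C$ to a set $C_1$ such that
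\begin{equation}\label{eq:step1}
\bar\mu>\delta\ \text{ on }C_1\cap\{c\leq\delta_4\},\qquad\bar v>\Lambda'\ \text{ on }C_1\cap\{\delta_2\leq c\leq\delta_3\}.
\end{equation}

\smallskip
\emph{Step 2: clearing one side of the gap.} The set $C_1\cap\{\delta_3\leq c\leq\Lambda',\ \bar v\leq\Lambda'\}$ is compact, since $\mu\leq\Lambda'$ on it. Its projection to the $w'$-plane lies in a disc. Let $H(w')$ be a compactly supported Hamiltonian whose time-one map takes this disc into $\{b>\Lambda'\}$. Choose $\beta_1$ compactly supported in $(\delta_2,\infty)$ and equal to $1$ on $[\delta_3,\Lambda']$, and $\beta_2$ compactly supported in $\R$ and equal to $1$ on $[0,\Lambda']$. Let $C_2$ be the image of $C_1$ under the time-one map of
\[
\beta_1(c)\beta_2(v_2)\cdots\beta_2(v_d)H(w').
\]
This flow preserves $c,v_2,\dots,v_d$. A point of $C_2$ with $c\geq\delta_3$ satisfies $c>\Lambda'$, $\bar v>\Lambda'$ or $b>\Lambda'$. Using $v_1=c+jb$ and \eqref{eq:step1}, we obtain
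\begin{equation}\label{eq:step2}
\bar\mu>\delta\ \text{ on }C_2\cap\{c<\delta_2\},\qquad\max_iv_i>\Lambda'\ \text{ on }C_2\cap\{c\geq\delta_2\}.
\end{equation}

\smallskip
\emph{Step 3: clearing the other side.} Let $C_3=C_2\cap\{v_1\leq\Lambda+1\}$. We claim that $\bar\mu>\delta$ on $C_3$. This is part of \eqref{eq:step2} where $c<\delta_2$. At a point of $C_3$ with $c\geq\delta_2$, we have $b\leq v_1\leq\Lambda+1$, and $\bar v>\Lambda'$ by \eqref{eq:step2}. Hence $\bar\mu>\Lambda'-k(\Lambda+1)>\delta$.

The sublevel sets of $\bar\mu$ in $C_3$ are compact, because $c\leq\Lambda+1$ there. Since
\[
\max(v_2-jb,\ v_3-kb,\ \dots,\ v_d-kb)\geq\bar\mu,
\]
the projection of $C_3$ to the $(\bar y,w)$-space satisfies the assumptions of the lemma for $(d-1,j)$. Let $H'_t(\bar y,w)$ be the Hamiltonian provided by induction for the constant $\Lambda$. Choose $\beta_3$ compactly supported and equal to $1$ on $[0,\Lambda]$. The flow of $\beta_3(v_1)H'_t(\bar y,w)$ preserves $v_1$, and its time-one map takes $C_2\cap\{v_1\leq\Lambda\}$ into $\{\bar v>\Lambda\}$. So it takes $C_2$ into $\{\max_iv_i>\Lambda\}$.

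All three Hamiltonians are $\Z_k$-invariant and compactly supported. The first two are supported in $\{v_1-jb>\delta\}$ and the third in $\{\bar v-jb>\delta\}$. Their concatenation has the required properties.
\end{proof}

\section{Contact camel theorems}\label{se:thm}

\subsection{The obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Suppose that the ball passes. By compactness, a slightly larger ball passes as well, and so does every smaller one. We may thus assume that
\[
\nu:=k/A\in(m-1,m).
\]
In particular $A>1$. Precede the given isotopy by a cut-off lift of a translation. We obtain a compactly supported contact isotopy $(\phi_s)_{s\in[0,2]}$, with $\phi_0=\id$, such that the hypersurfaces $\Sigma_s=\phi_s(\partial B(A)\times S^1)$ satisfy
\begin{equation}\label{eq:sigma}
\Sigma_1\subset\widehat P_-,\qquad\Sigma_2\subset\widehat P_+,\qquad\Sigma_s\cap\{q_n=0\}\subset\{mu'<k\}\quad\text{for }s\in[1,2].
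\end{equation}
Let $(\Phi_s)$ be its lift to $M^*$, as in Subsection~\ref{se:symp}.

\smallskip
\emph{Step 1: the Hamiltonians.} For $\tau>0$, define homogeneous functions on $M^*$ by
\[
\ell=u-Ax,\qquad h=\ell^2/\varrho,\qquad H_\tau=\nu\ell+\tau h.
\]
The flow of $H_\tau$ preserves $x$ and $u$, and satisfies
\[
\dot\theta=k-\tau\partial_xh=k+\tau\ell\,\frac{Ax^2+xu+2Au^2}{\varrho^3}.
\]
The numerator is positive because $A>1$. A $1$-periodic orbit with winding number $k$ would therefore lie in $\{\ell=0\}$. But there $z\neq0$, and $z$ makes $\nu\notin\Z$ turns in unit time. So there is no such orbit.

Fix $\tau_0>0$ with $\nu+\tau_0<m$, and let $\tau_1>\tau_0$ be large. For $s\in[-1,0]$, set $G_s=H_{\tau(s)}$, where $\tau(s)$ goes from $\tau_0$ to $\tau_1$. For $s\in[0,2]$, set $G_s=H_{\tau_1}\circ\Phi_s^{-1}$. With a suitable parametrization this family is smooth. It satisfies the assumption of Lemma~\ref{lem:def}, since $\Phi_s$ is symplectic and preserves winding numbers.

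If $\tau_1$ is large enough, there is $\varepsilon>0$ such that, on $M^*$,
\begin{align}
G_s+kx&\geq\varepsilon\varrho&&\text{for all }s\in[-1,2],\label{eq:a}\\
G_s+kx-mu'&\geq\varepsilon\varrho&&\text{whenever }(s,q_n)\in J,\label{eq:b}
\end{align}
where
\[
J=\big(\{1\}\times[0,\infty)\big)\cup\big([1,2]\times\{0\}\big)\cup\big(\{2\}\times(-\infty,0]\big).
\]
Indeed, by homogeneity and compactness it suffices to show that the left-hand sides are positive on $\{\varrho=1\}$. For $s\leq0$ we have $G_s+kx=\nu u+\tau(s)h>0$. For $s\geq0$, the non-negative function $h\circ\Phi_s^{-1}$ vanishes exactly on the cone over $\Sigma_s$. On this cone $G_s=0$ and $x>0$. If moreover $(s,q_n)\in J$, then $kx>mu'$ by \eqref{eq:sigma}. The left-hand sides are thus positive on a neighborhood, independent of $\tau_1$, of the zero set of $h\circ\Phi_s^{-1}$. They are positive outside of it once $\tau_1$ is large.

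We now fix $N>2m$ such that Lemma~\ref{lem:def} applies, with $s_0=-1$, and such that $e_m>\nu+\tau_0$.

\smallskip
\emph{Step 2: the target sphere.} Let $\R^N$ be the space of periodic sequences $x$. Put
\[
Y_0=\R^N\oplus E_{\leq0},\qquad W=E_1\oplus\dots\oplus E_{m-1},
\]
and let $\Pi:\mathcal L\to Y_0\oplus W$ be the map that forgets $\theta$ and projects $z$ orthogonally. If $\Pi(\gamma)=0$, then $x\equiv0$ and $Q(z)\geq e_m\la u\ra$. As $G_{-1}=(\nu+\tau_0)u$ on $\{x=0\}$, it follows that $f_{-1}(\gamma)\geq0$. Hence $\Pi\circ\Psi$ does not vanish.

\smallskip
\emph{Step 3: the test sphere.} Let $X_0\subset\mathcal L$ be the subspace defined by
\[
\theta(t)=kt,\qquad z'\in E'_{\leq0},\qquad q_n\text{ is constant},
\]
with $x$ and $p_n$ arbitrary. Put $V=E'_1\oplus\dots\oplus E'_m$ and $X=X_0\oplus V$. The last coordinate plane does not contribute to $Q$ on $X$. Hence $Q\leq0$ on $X_0$, and $Q\leq m\la u'\ra$ on $X$. The difference $\widetilde G_s-G_s$ is bounded, so \eqref{eq:a} and \eqref{eq:b} give a constant $C$ such that $f_s(\gamma)\leq C-\varepsilon\la\varrho\ra$ in each of the cases
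\begin{equation}\label{eq:cases}
\gamma\in X_0\text{ and }s\in[-1,2],\qquad\text{or}\qquad\gamma\in X\text{ and }(s,q_n)\in J.
\end{equation}
If $S\subset X$ is a sufficiently large sphere centered at the origin, then $\Psi(s,\gamma)$ is defined for all $\gamma\in S$ and $s$ as in \eqref{eq:cases}.

Consider the invariant linear function $q_n$ as a height function on $S$. The two poles belong to $X_0$. Let $\beta:S\to S$ be the equivariant map that collapses a band around the equator onto the equator, along the meridians. Let $\sigma:S\to[1,2]$ be a continuous function of the height, equal to $1$ above the band and to $2$ below it. Then $(\sigma(\gamma),q_n(\beta(\gamma)))\in J$ for all $\gamma\in S$, so we can define the equivariant map
\[
g:S\to(Y_0\oplus W)\setminus\{0\},\qquad g(\gamma)=\Pi\big(\Psi(\sigma(\gamma),\beta(\gamma))\big).
\]

On $S\cap X_0$, the map $\beta$ is equivariantly homotopic to the identity within $S\cap X_0$. By the first case of \eqref{eq:cases}, we may also deform $\sigma$ to the constant $-1$ there. The restriction of $g$ to $S\cap X_0$ is thus equivariantly homotopic to that of $\Pi$. Write $\Pi|_{X_0}=(\Pi_0,\Pi_W)$. The map $\Pi_0:X_0\to Y_0$ is injective because $Q\leq0$ on $X_0$. Both spaces have dimension $N+n(N+1)$, so it is an isomorphism. We deform $\Pi_W$ linearly to $0$ and identify $Y_0$ with $X_0$ by $\Pi_0$. After normalization, $g$ becomes an equivariant map $S(X_0\oplus V)\to S(X_0\oplus W)$ whose restriction to $S(X_0)$ is equivariantly homotopic to the inclusion.

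By Subsection~\ref{se:loops}, $V$ and $W$ are the representations of Lemma~\ref{lem:BU} for $d=n-1\geq m$. We conclude that $m\geq2$ and that $k$ divides $(m-1)!$, contrary to the assumption.
\end{proof}

\subsection{The construction}

\begin{lem}\label{lem:pass}
If a compactly supported contact isotopy takes $\widehat B(A)$ into $\{u'<a\}$, then the ball of capacity $A$ passes through the hole of capacity $a$.
\end{lem}

\begin{proof}
Continue the isotopy by the contact lift of $(q_n,p_n)\mapsto(e^tq_n,e^{-t}p_n)$, until $u'+\pi p_n^2<a$ on the image of $\widehat B(A)$. The trace of $\widehat B(A)$ under the whole isotopy is compact. After conjugation by the lift of a long translation in the negative $q_n$-direction, it lies in $\widehat P_-$. Now translate in the positive $q_n$-direction until the image lies in $\widehat P_+$. This preserves $u'+\pi p_n^2$, so the image never meets $\widehat P_a$. Finally, cut off the contact Hamiltonian away from the trace of the ball.
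\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
By Lemma~\ref{lem:pass}, only the first assertion needs a proof. Put $d=n-1$ and $A_0=k/m$. We use the coordinates of Subsection~\ref{se:twist}, with $w=y_n$, $b=v_n$ and $v'=v_1+\dots+v_d$.

\smallskip
\emph{Case \textup{(i)}.} Take $\rho=(1/A_0,\dots,1/A_0,0)$, and consider the region $\{u'>A_0\}$, which corresponds to $\Omega_-=\{v'>A_0\}$. The deck transformation acts on $\Omega_-$ as an element of the group $\Z_k$ of Lemma~\ref{lem:push}, for $j=k$. By \eqref{eq:twist}, the part of $\widehat B(A)$ in this region corresponds to the closed set
\[
C=\{v'\geq T(A+b)\},\qquad T=\frac{A_0}{A-A_0}>dk.
\]
The maximum defining $\mu$ is at least the average of its terms. On $C$, we thus have
\[
\mu\geq\frac{v'-dkb}d\geq\frac{TA+(T-dk)b}d>A_0.
\]
This also shows that $b$, and hence every $v_i$, is bounded on each sublevel set of $\mu$ in $C$. Lemma~\ref{lem:push} applies with $\delta=A_0$, and the Hamiltonian that it provides is compactly supported in $\Omega_-$. The lift of its flow fixes $\{u'\leq A_0\}$, and takes the rest of $\widehat B(A)$ into $\{v'>\Lambda\}$. On the latter set $u'=A_0v'/(v'-A_0)$, which is less than $a$ if $\Lambda$ is large.

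\smallskip
\emph{Case \textup{(ii)}.} Take $\rho=(1/A_0,\dots,1/A_0)$, and consider the region $\{u<A_0\}$, which corresponds to $\Omega_+=\C^n$. The deck transformation acts as a scalar $k$-th root of unity, hence as an element of the group of Lemma~\ref{lem:push} for $j=k-1$. By \eqref{eq:twist}, the part of $\{u'\geq a\}$ in this region corresponds to the closed set
\[
C=\{v'\geq T(A_0+b)\},\qquad T=\frac a{A_0-a}=\frac{A_0}{A_0-a}-1>dk-1.
\]
On $C$ we have
\[
\mu\geq\frac{v'-(dk-1)b}d\geq\frac{TA_0+(T-dk+1)b}d>0,
\]
and the sublevel sets of $\mu$ in $C$ are compact as before. The set $\widehat B(A)$ corresponds to a compact ball in $\Omega_+$. Lemma~\ref{lem:push}, with $\delta=0$ and $\Lambda$ large, gives an isotopy $(\psi_t)$ such that $\psi_1(C)$ misses this ball. The lift of $(\psi_t^{-1})$ takes $\widehat B(A)$ into $\{u'<a\}$.
\end{proof}

\subsection{The staircase}
We will use two standard facts. First, if $k/m<k'/m'$ are consecutive elements of $\F_n$ in lowest terms, then
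\begin{equation}\label{eq:farey}
\frac{k'}{m'}-\frac km=\frac1{mm'},\qquad m+m'\geq n.
\end{equation}
Second, if $A<1$, a compactly supported contact isotopy takes $\widehat B(A)$ into $\widehat B(\varepsilon)$, for any given $\varepsilon>0$ \cite[Thm.~1.3]{EKP}. By Lemma~\ref{lem:pass}, such a ball passes through every hole.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $[a,A]$ meets $\F_n$, the ball does not pass, by Theorem~\ref{thm:rigid}. Assume that it does not meet $\F_n$. The case $A<1$ has just been settled. Otherwise, there are consecutive elements of $\F_n$ with $k/m<a\leq A<k'/m'$. For $n=2,3,4$, the elements of $\F_n$ between the integers $l$ and $l+1$ are obtained by adding $l$ to
\[
\{0,1\},\qquad\{0,\tfrac12,1\},\qquad\{0,\tfrac13,\tfrac12,\tfrac23,1\}
\]
respectively. So $m'=n-1$ or $m=n-1$. By \eqref{eq:farey}, Theorem~\ref{thm:flex}(i) applies to $k/m$ in the first case, and Theorem~\ref{thm:flex}(ii) applies to $k'/m'$ in the second.
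\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kappa}]
Let $A\notin\F_n$. If $A<1$, then $\kappa_n(A)=0$. Otherwise $k/m<A<k'/m'$ for two consecutive elements of $\F_n$, and \eqref{eq:farey} gives
\[
\frac1{(n-1)m}+\frac1{(n-1)m'}>\frac{k'}{m'}-\frac km.
\]
Therefore, for some $a<A$, either Theorem~\ref{thm:flex}(i) applies to $k/m$ or Theorem~\ref{thm:flex}(ii) applies to $k'/m'$. Thus $\kappa_n(A)<A$. The second assertion combines Theorem~\ref{thm:rigid} with Theorem~\ref{thm:flex}(i), and the third follows from the first two.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyl}]
The condition is necessary by \cite[Thm.~1.2]{EKP}, and it is sufficient when $A<1$ by the result recalled above. If $k<a\leq A<k+1$ with $k\geq1$, Theorem~\ref{thm:flex}(i) in dimension $5$ gives a contact isotopy $(\phi_t)$ of $\C^2\times S^1$ taking $\{u_1+u_2\leq A\}$ into $\{u_1<a\}$. Let $(\Phi_t)$ be its lift to the symplectization. The product $\Phi_t\times\id_{\C^{n-2}}$ preserves the Liouville form and commutes with dilations. It induces a contact isotopy of $\C^n\times S^1$ that covers $(\phi_t)$, and hence takes $\widehat B(A)$ into $\{u_1<a\}$. It remains to cut it off away from the trace of $\widehat B(A)$.
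\end{proof}

\end{document}
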